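\documentclass{article}
\usepackage[a4paper, total={6in, 10in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\mom}{\mathsf p}
\newcommand{\dd}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\nn}[1]{[\![#1]\!]}

\title{Giant non-equilibrium fluctuations for\\ SEP($\alpha$) in a lattice fluid with open boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive giant non-equilibrium fluctuations from an interacting particle system. The system is a three-dimensional lattice gas with exclusion, horizontal velocities and momentum conserving collisions. Its particles carry two colours, which are exchanged as in SEP($\alpha$) and renewed by two reservoirs. No rate depends on the size $N$ of the system. We prove that the stationary fluctuations of the colour are $N$ times larger than in the central limit theorem, that they are asymptotically Gaussian, and that the limit obeys the $|k|^{-4}$ law of Kirkpatrick, Cohen and Dorfman.
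\end{abstract}

\section{Introduction}

A conservative system driven by reservoirs develops correlations at macroscopic distances. For purely diffusive systems they were computed by Spohn \cite{Sp}, and they are described by the Macroscopic Fluctuation Theory \cite{MFT}. In a three-dimensional box of side $N$ the density fluctuates by $N^{-3/2}$, as in equilibrium, and a density gradient adds a term of order $|k|^{-2}$ to the structure factor. A basic example is the partial exclusion process SEP($\alpha$), whose non-equilibrium fluctuations with open boundary were obtained in one dimension by Franceschini, Gon\c calves, Jara and Salvador \cite{FGJS}.

In a fluid the effect is much stronger, because momentum is conserved. A thermal fluctuation of the velocity has size $N^{-3/2}$ and lasts for a time $N^2$. It transports a concentration $c$ with gradient $1/N$, and so it should change $c$ by $N^{-1/2}$. The predicted structure factor is proportional to
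\begin{equation}\label{KCD}
\frac{|\nabla c|^2\sin^2\phi}{D(D+\nu)|k|^4},
\end{equation}
where $D$ is the diffusivity, $\nu$ the viscosity and $\phi$ the angle between $k$ and $\nabla c$. This law was found for temperature gradients by Kirkpatrick, Cohen and Dorfman \cite{KCD}, see also \cite{RP}, and for mixtures by Law and Nieuwoudt \cite{LN}. These \emph{giant fluctuations} have been observed in experiments \cite{VG,OS}. The question addressed here is whether they can be derived from a microscopic dynamics.

We show that they can. We let the capacities of SEP($\alpha$) be the occupation numbers of a lattice fluid of the type introduced by Esposito, Marra and Yau \cite{EMY}. In the non-equilibrium stationary state, the concentration then fluctuates by $N^{-1/2}$. The limit is Gaussian, and its covariance is the anisotropic form of \eqref{KCD}.

Let us recall what was known. Stationary fluctuations have been obtained for exclusion processes \cite{LMO,GJMN,DPS}, and recently for the zero-range process \cite{GNR} and for exclusion with energy \cite{DC}. Time-dependent fluctuations of nonlinear models in $d\le3$ are treated in \cite{JM,LS}. All these limits are taken on the central limit scale. For momentum conserving lattice gases one knows the incompressible limit \cite{EMY}, its large deviations \cite{QY} and the equilibrium fluctuations \cite{BEM}. With reservoirs and weak asymmetry, the hydrodynamic limit is in \cite{Si}. Giant fluctuations have been analysed beyond the linear approximation in \cite{DFV,EJ}, starting from a scalar advected by a prescribed Gaussian velocity. To our knowledge, they had not been proved for a particle system.

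The main difficulty is that the correlation functions satisfy no closed equation, in contrast with \cite{FGJS}. The model is non-gradient and non-reversible, and the asymmetry is not weak. Duality survives only conditionally on the history of the fluid. It leads to a random walk in a dynamic environment, whose mean displacement at time $N^2$ must be found up to $o(N^{1/2})$. Quantitative homogenization \cite{AKM} and renormalization \cite{BK} rest on mixing assumptions that are not known for this environment, which carries sound waves.

Our argument borrows the induction on scales from these theories. When two time intervals are concatenated, the long-wave part of the mean displacement is additive, up to the divergence of a product of a backward and a forward displacement. A weak decorrelation estimate for this product turns out to be enough. With it, we improve a qualitative bound to a nearly optimal one, and then show that the product does not contribute to the limit.

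To summarize, Theorem \ref{th1} identifies the colour fluctuations with a linear functional of the past momentum of the fluid, and Theorem \ref{th2} gives their limit. There is no smallness assumption on the rates or on the difference between the reservoirs. There are two restrictions. The reservoirs act on the colours only, so the fluid is periodic. Also, although particles jump in all three directions, their velocities are horizontal. This is needed for the decorrelation estimate, Lemma \ref{vertical}, and we do not treat velocity sets which span $\R^3$.

In Section \ref{s2} we define the model and state the results, and in Section \ref{s3} we deduce them from two propositions. The first is proved in Section \ref{s4}, using the results on the dual walk of Section \ref{s5}. The second is proved in Appendix \ref{aB}, using the fluctuation--dissipation decomposition of Appendix \ref{aA}.

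\section{The model and statement of results}\label{s2}

\subsection{The model: SEP($\alpha$) in a lattice fluid}

Fix an integer $\alpha\ge1$ and real numbers $\gamma>1/2$, $\theta\in(0,1)$ and $\rho^\ell,\rho^r\in[0,1]$. Let $\T_N=(\Z/N\Z)^3$ and $\mathcal V=\{\pm e_1,\pm e_2\}$. Each site $x$ holds $\alpha$ particles at rest and $\eta(x,v)\in\{0,1\}$ particles of velocity $v\in\mathcal V$. The mass and the momentum at $x$ are
\[
m(x)=\alpha+\sum_v\eta(x,v),\qquad \mom_a(x)=\eta(x,e_a)-\eta(x,-e_a),\quad a=1,2.
\]
The \emph{fluid} $\eta$ has two kinds of moves.
\begin{itemize}
\item[(F1)] A particle of velocity $v$ jumps from $x$ to $x+e$, $|e|=1$, at rate $\gamma+e\cdot v/2$, provided that $\eta(x+e,v)=0$.
\item[(F2)] If the set of velocities present at a site is $\{e_1,-e_1\}$, it becomes $\{e_2,-e_2\}$ at rate one, and conversely.
\end{itemize}
We call $\{x_1=0\}$ the \emph{wall} and $\Lambda_N=\{1,\dots,N-1\}\times(\Z/N\Z)^2$ the \emph{bulk}. Each particle in the bulk is red or blue, and $\xi(x)$ is the number of red particles at $x$.
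\begin{itemize}
\item[(C1)] A particle that jumps from $x$ takes with it a colour drawn uniformly from the $m(x)$ colours present at $x$.
\item[(C2)] Any two particles at neighbouring sites exchange their colours at rate one.
\item[(C3)] A colour which moves into the wall is erased. A colour which moves from the wall to $\{x_1=1\}$ (resp.\ $\{x_1=N-1\}$) is red with probability $\rho^\ell$ (resp.\ $\rho^r$), independently of everything else.
\end{itemize}
By (C2), a red colour moves from $x$ to $y$ at rate $\xi(x)(m(y)-\xi(y))$. This is partial exclusion with site-dependent capacities, as in \cite{FRS}. For $\eta\equiv0$ it is SEP($\alpha$) with open boundary.

\subsection{Stationary measures}

The Bernoulli product measure $\mu$ of density $\theta$ is invariant for the fluid. We denote by $\mathbb P$ the law of the stationary history $\omega=(\eta_t)_{t\in\R}$. Every colour is eventually renewed at the wall, so $(\eta,\xi)$ has exactly one stationary law whose first marginal is $\mu$. We always work in this stationary state. Set
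\[
\bar m=\alpha+4\theta,\qquad \kappa=1-2\theta,\qquad \chi=2\theta(1-\theta),\qquad \bar\rho(u)=\rho^\ell+(\rho^r-\rho^\ell)u_1 .
\]

\subsection{Non-equilibrium fluctuations}

\subsubsection{The test functions and the fluctuation fields}

Let $\T=\R/\Z$. Let $\mathcal S$ be the space of functions on $[0,1]\times\T^2$ whose odd, $2$-periodic extension in $u_1$ is smooth. They vanish at $u_1=0,1$, so we may also view them as continuous functions on $\T^3$. For $f\in\mathcal S$ and $g\in C(\T^3)$, define
\[
Y^N_t(f)=\frac1{N^{5/2}}\sum_{x\in\Lambda_N}f\big(\tfrac xN\big)\Big(\xi_{tN^2}(x)-\bar m\bar\rho\big(\tfrac xN\big)\Big),\qquad
P^N_t(g)=\frac1{N^{3/2}}\sum_{x\in\T_N}g\big(\tfrac xN\big)\,\mom_{1,tN^2}(x).
\]
The momentum field has the usual normalization, while the colour field is divided by an extra factor $N$.

\subsubsection{Main results}

\begin{theorem}[Advection by the thermal momentum]\label{th1}
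There is a positive definite matrix $D=\mathrm{diag}(D_1,D_1,D_3)$, depending only on $\alpha,\gamma,\theta$, with the following property. Let $S_t$ be the semigroup of $\mathrm{div}(D\nabla)$ on $[0,1]\times\T^2$ with Dirichlet boundary conditions. For all $f\in\mathcal S$ and $t\in\R$,
\[
\lim_{N\to\infty}\E\Big|Y^N_t(f)+\kappa(\rho^r-\rho^\ell)\int_0^\infty P^N_{t-s}(S_sf)\,ds\Big|=0 .
\]
\end{theorem}

For $\nu_*\ge0$ and $k\in2\pi\Z^3$, set
\[
\Xi(k)=\frac{k_2^2}{k_1^2+k_2^2},\qquad \nu(k)=\gamma|k|^2+\nu_*k_1^2\,\Xi(k),
\]
with $\Xi(k)=1$ if $k_1=k_2=0$. Let $\mathcal W$ be the centred Gaussian field on $\R\times\T^3$ with covariance
\[
\E[\mathcal W_t(g)\mathcal W_s(h)]=\chi\sum_{k}\Xi(k)\,e^{-\nu(k)|t-s|}\,\hat g(k)\overline{\hat h(k)} .
\]
It is the first component of the stationary solution of a stochastic Stokes equation.

\begin{theorem}[Giant fluctuations]\label{th2}
Let $\theta\ne1/2$. There is $\nu_*\ge0$, depending only on $\gamma$ and $\theta$, such that the finite-dimensional distributions of $(Y^N_t(f);\,t\in\R,\,f\in\mathcal S)$ converge to those of the Gaussian field
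\[
Y_t(f)=-\kappa(\rho^r-\rho^\ell)\int_0^\infty\mathcal W_{t-s}(S_sf)\,ds .
\]
This field is the stationary solution of $\partial_tY=\mathrm{div}(D\nabla Y)-\kappa(\rho^r-\rho^\ell)\mathcal W$ with Dirichlet boundary conditions.
\end{theorem}

\begin{corollary}[The $|k|^{-4}$ law]\label{cor}
Let $\theta\ne1/2$, let $k\in2\pi\Z^3$ with $k_1k_2\ne0$, and let $f(u)=2\sin(k_1u_1)\cos(k_2u_2+k_3u_3)$. Then $Y^N_0(f)$ converges in law to a centred Gaussian variable of variance
\[
\chi\kappa^2(\rho^r-\rho^\ell)^2\,\frac{\Xi(k)}{(k\cdot Dk)\big(k\cdot Dk+\nu(k)\big)} .
\]
\end{corollary}

\noindent\textbf{Notation.} We write $\lesssim$ for an inequality up to a constant which is independent of $N$ and of the time and length scales involved. We take $N$ large throughout. \emph{Dyadic} numbers are $1,2,4,\dots$. The norm of $L^p(\mathbb P)$ is $\|\cdot\|_p$, and that of $\ell^p$ is $|\cdot|_p$. For a field $F$ which is stationary in space, $\|F\|_p=\|F(0)\|_p$. We write $Z=O_*(a)$ if $\|Z\|_p\le C_pa$ for every $p<\infty$. From now on $\nabla$ is the lattice gradient, $\partial$ is the gradient of a smooth function, and $\tau_x$ is the translation by $x$.

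\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{s3}

\subsection{The dual walk}

Replace the colours by distinct labels, which move by (C1) and (C2) on the whole torus, and lift the picture periodically to $\Z^3$. Given $\omega$, the position $X_t$ of one label is a Markov chain. It jumps from $x$ to a neighbour $y$ at rate $m_t(y)$. If a fluid particle jumps from $x$ to $y$ at time $t$, the label follows with probability $1/m_{t-}(x)$. This chain maps the measure $m_s$ to $m_t$. For $I=[s,t]$, define
\[
U_Ig(x)=E^\omega_{s,x}[g(X_t)],\qquad b_I(x)=E^\omega_{s,x}[X_t-x],\qquad \langle f,g\rangle_t=\sum_xm_t(x)f(x)g(x).
\]
The adjoint $U^*_I:\ell^2(m_s)\to\ell^2(m_t)$ is the transition operator of the chain which traces a uniformly chosen label backwards from time $t$. Let $b_I^*$ be the mean displacement of that chain. A tilde means that the chain is killed (for $U$) or stopped (for $b$) when it leaves the slab $0<x_1<N$.

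The law $\mathbb P$ is invariant under reflections of the axes and under the exchange of the first two axes, acting on both positions and velocities. It is also invariant under
\begin{equation}\label{rev}
\eta_t(x,v)\longmapsto\eta_{-t}(x,-v),
\end{equation}
which exchanges the forward and backward chains and changes the sign of the momentum. Hence every estimate for $U,b$ also holds for $U^*,b^*$.

Let $g_\tau=U^*_{[s,\tau]}g$. Between fluid moves, $g_\tau$ solves the heat equation with conductances $m(x)m(y)$ and speed measure $m$. At a fluid move, $\langle g_\tau,g_\tau\rangle_\tau$ does not increase, by Jensen's inequality. Since $1\le m\le\alpha+4$,
\begin{equation}\label{energy}
|g_t|_2^2+\int_s^t|\nabla g_\tau|_2^2\,d\tau\lesssim|g|_2^2 .
\end{equation}
This holds for every $\omega$, on $\Z^3$, on $\T_N$ and for the killed chain. By Poincar\'e's inequality, $\tilde U_{[s,t]}$ has norm $\lesssim e^{-(t-s)/CN^2}$ on $\ell^2(\Lambda_N)$. Nash's argument, applied to $U$ and $U^*$, gives
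\begin{equation}\label{nash}
P^\omega_{s,x}(X_t=y)\lesssim(1+t-s)^{-3/2}
\end{equation}
on $\Z^3$, and the same bound with $N^{-3}$ added on $\T_N$.

Let $\mathbf E$ be the annealed expectation for the walk started at the origin, with the fluid weighted by $m_0(0)/\bar m$. Under this law the environment seen from the walk is stationary. We show in Section \ref{s5} that, for every $p<\infty$,
\begin{equation}\label{mom}
\mathbf E\sup_{\tau\le t}|X_\tau|^p\le C_pt^{p/2},\qquad 1\le t\le N^2 .
\end{equation}
Set
\[
b_t=b_{[0,t]},\qquad F_t=m_0\,b^*_{[-t,0]}\otimes b_{[0,t]},\qquad B(t)=t^{-1/2}\|b_t\|_2,\qquad\Gamma(t)=t^{-1}\|F_t\|_2 .
\]
By \eqref{mom}, $B$ and $\Gamma$ are bounded on $[1,N^2]$. By interpolation, for each $\delta>0$ there is $p>2$ such that
\begin{equation}\label{interp}
\|b_t\|_p\lesssim\sqrt t\,B(t)^{1-\delta}.
\end{equation}

\begin{lemma}\label{dual}
In $L^2$,
\[
Y_0^N(f)=(\rho^r-\rho^\ell)N^{-7/2}\sum_{x\in\Lambda_N}f\big(\tfrac xN\big)\,m_0(x)\,e_1\cdot\tilde b^*_{(-\infty,0]}(x)+O(N^{-1}).
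\]
\end{lemma}

\begin{proof}
A colour is red with probability $\rho^\ell$ or $\rho^r$, according to whether its backward path leaves the slab at $x_1=0$ or at $x_1=N$. Therefore
\[
\E[\xi_0(x)\,|\,\omega]=m_0(x)\Big(\bar\rho\big(\tfrac xN\big)+\frac{\rho^r-\rho^\ell}{N}\,e_1\cdot\tilde b^*_{(-\infty,0]}(x)\Big).
\]
Replacing $m_0\bar\rho$ by $\bar m\bar\rho$ changes $Y_0^N(f)$ by $O(N^{-1})$.

It remains to bound the variance given $\omega$, for which we follow the classical argument for symmetric exclusion \cite{Li}. Attach the colours to individual particles, and permute those at $x$ uniformly before each jump from $x$. We claim that the conditional covariances between distinct particles are non-positive. If particles $i,j$ with mean colours $c_i,c_j$ swap with probability $a$, their covariance decreases by $a(1-a)(c_i-c_j)^2$, and the other covariances are replaced by convex combinations. Renewing the colour of $i$ with probability $a$ multiplies its covariances by $1-a$. Given $\omega$, the evolution is a limit of compositions of such operations. Starting from a deterministic colouring at a time tending to $-\infty$ proves the claim. Splitting $f$ into its positive and negative parts, we get $\mathrm{Var}(Y_0^N(f)|\omega)\lesssim N^{-2}$.
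\end{proof}

\subsection{The main estimates}

For a random field on $\Lambda_N$, let $\nn{F}^2=N^{-3}\sum_{x\in\Lambda_N}\E|F(x)|^2$.

\begin{proposition}\label{key}
There are $c>0$ and diagonal matrices $D^N$, converging to a positive definite matrix $D=\mathrm{diag}(D_1,D_1,D_3)$, such that the following hold.
\begin{enumerate}
\item[(a)] For every $\delta>0$ and dyadic $t\le N^2$, $\|b_t\|_2\lesssim t^{1/4+\delta}$.
\item[(b)] For dyadic $t\le N^2$ and deterministic weights $|w|\le N^{-3}$,
\[
\Big\|\sum_{x\in\T_N}w(x)\big(F_t(x)-\E F_t\big)\Big\|_2\lesssim t^{1-c}N^{-1/2}.
\]
\item[(c)] Let $f\in\mathcal S$ and $\varphi_t(x)=S^N_{t/N^2}f(x/N)$, where $S^N$ is the Dirichlet semigroup with matrix $D^N$. For all $t\ge0$,
\[
\nn{\tilde U^*_{[0,t]}\varphi_0-\varphi_t}\lesssim N^{-c}e^{-ct/N^2}.
\]
\end{enumerate}
\end{proposition}

The instantaneous mass current through the bond $(0,e_a)$, $a=1,2$, is $\gamma(m(0)-m(e_a))+J_a$, where
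\begin{equation}\label{J}
J_a=\tfrac12(A_a^+-A_a^-),\qquad A_a^\pm=\big(\eta(0,\pm e_a)-\eta(e_a,\pm e_a)\big)^2 .
\end{equation}

\begin{proposition}\label{fluid}
Let $g\in L^1(\R;C(\T^3))$.
\begin{enumerate}
\item[(a)] $\int N^{-3/2}\sum_xg_t(\frac xN)\,\tau_x\big(J_1-\kappa\mom_1(0)\big)(\eta_{tN^2})\,dt\to0$ in $L^2$.
\item[(b)] If $\theta\ne1/2$, then $\int P_t^N(g_t)\,dt\to\int\mathcal W_t(g_t)\,dt$ in law, for some $\nu_*=\nu_*(\gamma,\theta)\ge0$.
\end{enumerate}
\end{proposition}

The effect of the wall is controlled by Proposition \ref{key}(a).

\begin{lemma}\label{wall}
For $\delta>0$ and dyadic $s\le N^2$, $\nn{\tilde b_{[0,s]}-b_s}^2\lesssim s^{1+\delta}/N$. In particular $\nn{\tilde b_{[0,s]}}\lesssim s^{1/4+\delta}$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the exit time, so that $b_s-\tilde b_{[0,s]}=E^\omega_{0,x}[X_s-X_\sigma;\sigma<s]$. The interval $[\lceil\sigma\rceil,s]$ is a union of intervals of distinct dyadic lengths $r<s$. The interval $I_j'=[(2j+1)r,(2j+2)r]$ occurs exactly when $\sigma\in I_j=(2jr,(2j+1)r]$. By the Markov property, the length $r$ contributes
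\[
E^\omega_{0,x}\Big[\sum_j\mathbf 1\{\sigma\in I_j\}\,b_{I_j'}(X_{(2j+1)r})\Big].
\]
The events in this sum are disjoint, and on each of them the walk visits the wall during $I_j$. Apply Jensen's inequality and average over the position of the wall. By stationarity, \eqref{mom} and \eqref{interp}, the squared norm of the contribution is at most a constant times
\[
\frac sr\,\mathbf E\Big[\frac{1+\sup_{\tau\le r}|X_\tau|}N\,\big|b_{[r,2r]}(X_r)\big|^2\Big]\lesssim\frac{s\,r^\delta}N .
\]
The increment over $[\sigma,\lceil\sigma\rceil]$ contributes $O(s/N)$ in the same way. Summing the norms over $r$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

We may take $t=0$. In this subsection $\tilde b^1=e_1\cdot\tilde b$, the sums $\langle\cdot,\cdot\rangle_t$ run over $\Lambda_N$, and errors are measured in $L^1$. By Lemma \ref{dual} and \eqref{rev}, we have to show that
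\begin{equation}\label{goal}
\mathcal A:=N^{-3}\big\langle\varphi_0,\tilde b^1_{[0,\infty)}\big\rangle_0=\kappa N^{1/2}\int_0^\infty P_t^N(S_tf)\,dt+o(N^{1/2}).
\end{equation}
For dyadic $r$, let
\[
\mathcal A(r)=N^{-3}\sum_{j\ge0}\big\langle\varphi_{jr},\tilde b^1_{[jr,(j+1)r]}\big\rangle_{jr}.
\]
Since $|\partial^i\varphi_t|\lesssim N^{-i}e^{-t/CN^2}$, each sum over $j$ below costs a factor $N^2/r$.

\medskip\noindent\textbf{Step 1: the largest scale.}
Let $r_*$ be dyadic and of order $N^{2-c/2}$. By the Markov property, $\mathcal A$ is obtained from $\mathcal A(r_*)$ by replacing $\varphi_{jr_*}$ with $\tilde U^*_{[0,jr_*]}\varphi_0$. For small $\delta$, Proposition \ref{key}(c) and Lemma \ref{wall} give
\[
\E|\mathcal A-\mathcal A(r_*)|\lesssim(N^2/r_*)\,N^{-c}\,r_*^{1/4+\delta}=o(N^{1/2}).
\]

\noindent\textbf{Step 2: the intermediate scales.}
With $I=[(j-1)r,jr]$ and $I'=[jr,(j+1)r]$, the Markov property gives
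\[
\mathcal A(2r)-\mathcal A(r)=N^{-3}\sum_{j\text{ odd}}\big\langle\tilde U_I^*\varphi_{(j-1)r}-\varphi_{jr},\tilde b^1_{I'}\big\rangle_{jr}.
\]
As $\varphi$ vanishes on the wall, killing may be replaced by stopping. Taylor's formula then shows that the first entry equals $\partial\varphi_{jr}\cdot\tilde b_I^*+O_*(rN^{-2}e^{-jr/CN^2})$. There are four contributions.
\begin{itemize}
\item The Taylor remainder gives $O(r^{1/4+\delta})$.
\item By Lemma \ref{wall}, removing both tildes from the main term costs
\[
(N^2/r)\,N^{-1}(r^{1+\delta}/N)^{1/2}r^{1/4+\delta}\le N^{1/2}r^{-1/4+2\delta}.
\]
\item What is left pairs $\partial\varphi_{jr}$ with a time shift of $F_r$. The mean of $F_r$ gives $O(1)$. Indeed $|\E F_r|\lesssim r$, and $N^{-3}\sum_x\partial\varphi_t(x)=O(N^{-2})$ because gradients of functions in $\mathcal S$ have integral zero.
\item By Proposition \ref{key}(b), $F_r-\E F_r$ gives $(N^2/r)N^{-1}r^{1-c}N^{-1/2}=N^{1/2}r^{-c}$.
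\end{itemize}
Summing over dyadic $r\in[r_0,r_*)$, we obtain
\[
\lim_{r_0\to\infty}\limsup_{N\to\infty}N^{-1/2}\,\E|\mathcal A(r_*)-\mathcal A(r_0)|=0 .
\]

\noindent\textbf{Step 3: a fixed scale.}
Fix $r_0$, let $I=[jr_0,(j+1)r_0]$, and view $\varphi=\varphi_{jr_0}$ as a function on $\T_N$. We omit the factors $e^{-jr_0/CN^2}$. At distance $d$ from the wall, $|\varphi|\lesssim d/N$ and $\|\tilde b_I-b_I\|_1\lesssim d^{-3}$. So removing the tilde changes the $j$-th term of $\mathcal A(r_0)$ by $O(N^{-2})$.

Let $\mathcal J_I(z)$ be the net number of fluid jumps from $z$ to $z+e_1$ during $I$. It equals the net number of labels crossing that bond. Hence
\[
\sum_z\varphi(z)\mathcal J_I(z)=\sum_xm_{jr_0}(x)\,E^\omega_{jr_0,x}\Big[\sum_{\text{jumps in }I}\varphi(z)\,e_1\cdot\Delta X\Big],
\]
where on the right $\{z,z+e_1\}$ is the bond crossed. Expand $\varphi(z)$ around $x$. The term of order zero is $\langle\varphi,e_1\cdot b_I\rangle_{jr_0}$. The term of order one pairs $\partial\varphi$ with a stationary field. After division by $N^3$, its mean is $O(N^{-2})$ as in Step 2, and its fluctuation is $O(N^{-5/2})$ by Lemma \ref{cone} below. The remainder, including the error from the corner of $\varphi$ at the wall, is $O(N^{-2})$. Thus
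\[
\mathcal A(r_0)=N^{-3}\sum_j\sum_z\varphi_{jr_0}(z)\mathcal J_{[jr_0,(j+1)r_0]}(z)+O(1).
\]
Write $\mathcal J$ as a martingale plus the integral of the instantaneous current. The martingale contributes $O(N^{-1/2})$. So does the term $\gamma(m(z)-m(z+e_1))$, after a summation by parts. In the term with $J_1$, a variance bound under $\mu$ lets us replace $\varphi_{jr_0}$ by $S_{t/N^2}f(\cdot/N)$ at a cost $o(N^{1/2})$. Proposition \ref{fluid}(a) now shows that $\mathcal A(r_0)$ equals the right-hand side of \eqref{goal}. \qed

\subsection{Proof of Theorem \ref{th2}}

By Theorem \ref{th1}, any linear combination of the variables $Y^N_{t}(f)$ equals $\int P^N_t(g_t)\,dt+o(1)$ for some $g\in L^1(\R;C(\T^3))$. The theorem follows from Proposition \ref{fluid}(b). In Corollary \ref{cor}, $S_sf=e^{-\lambda s}f$ with $\lambda=k\cdot Dk$, and
\[
\int_0^\infty\!\!\int_0^\infty e^{-\lambda(s+s')-\nu|s-s'|}\,ds\,ds'=\frac1{\lambda(\lambda+\nu)} .
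\]
This gives the stated variance. \qed

\section{Auxiliary estimates}\label{s4}

We prove Proposition \ref{key} from \eqref{mom} and three lemmas, whose proofs are in Section \ref{s5}.

\begin{lemma}\label{cone}
Let $s\ge1$. Let $F(x)$ be $m_0(x)$ times the $E^\omega_{0,x}$-mean of a functional of $(X_\tau-x)_{\tau\le s}$, bounded by a fixed polynomial in $s$ and the number of jumps. For deterministic $w$,
\[
\sum_{x\in\T_N}w(x)(F(x)-\E F)=O_*(s^C|w|_2).
\]
The same holds for the field $|K*F|^2$, with $(s\ell)^C$ in place of $s^C$, if $K$ is bounded and supported in a ball of radius $\ell$. For fixed $s$ and a fixed functional, $\E F$ converges as $N\to\infty$.
\end{lemma}

\begin{lemma}\label{vertical}
Let $\delta>0$ and $1\le\sqrt s\le L\le N$. If $w$ is supported in a cube of side $L$ and $|w|\lesssim L^{-3}$, then
\[
\Big\|\sum_xw(x)\big(F_s(x)-\E F_s\big)\Big\|_2\lesssim s\,\big(\sqrt s/L\big)^{1/2}\,\Gamma(s)^{1-\delta}.
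\]
\end{lemma}

\begin{lemma}\label{soft}
For each $\varepsilon>0$ there are $t_0,N_0$ such that $B(t)\le\varepsilon$ whenever $N\ge N_0$ and $t_0\le t\le N^2$.
\end{lemma}

Let $D_s=\mathbf E[X_s\otimes X_s]/2s$. By symmetry it is diagonal, with its first two entries equal. By \eqref{nash} and \eqref{mom}, its entries are bounded above and below for $1\le s\le N^2$.

\subsection{The low frequencies of the mean displacement}

Let $a_s=m_0b_s$, which is centred by symmetry. Let $\Pi_q$ be the projection of $\ell^2(\T_N)$ on the Fourier modes $e^{ik\cdot x}$ with $|k|\le q$.

\begin{lemma}\label{low}
Let $\delta>0$, let $s$ be dyadic, and let $N^{-1}\le q\le s^{-1/2}$. With sums over dyadic $r$,
\[
\|\Pi_qa_s\|_2\lesssim sq^{3/2}\Big(1+\sum_{r<s}r^{1/4}\Gamma(r)^{1-\delta}\Big)+sq^2\sum_{r<s}r^{1/2}B(r)^{1-\delta}.
\]
\end{lemma}

\begin{proof}
Let $\varphi=\Pi_q\varphi$, possibly random, be viewed as a trigonometric polynomial. By the Markov property,
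\[
\langle\varphi,b_{[-r,r]}\rangle_{-r}=\langle\varphi,b_{[-r,0]}\rangle_{-r}+\langle\varphi,b_r\rangle_0+\big\langle U^*_{[-r,0]}\varphi-\varphi,b_r\big\rangle_0 .
\]
Let $\Delta$ be the backward displacement from $(0,y)$ in time $r$. By Taylor's formula,
\[
\big|U^*_{[-r,0]}\varphi-\varphi-\partial\varphi\cdot b^*_{[-r,0]}\big|(y)\lesssim\sup_z\frac{|\partial^2\varphi(y+z)|}{(1+q|z|)^2}\;E^\omega\big[|\Delta|^2(1+q|\Delta|)^2\big].
\]
The last factor is $O_*(r)$. The supremum has $\ell^2$ norm $\lesssim q^2|\varphi|_2$, as one sees by writing $\varphi$ as its convolution with a rapidly decaying kernel of width $1/q$. Optimizing over $\varphi$ and using \eqref{interp}, we get
\[
\|\Pi_qa_{2r}\|_2\le2\|\Pi_qa_r\|_2+Cq\,\|\Pi_q(F_r-\E F_r)\|_2+Cq^2r^{3/2}B(r)^{1-\delta}.
\]
By Parseval's identity, $\|\Pi_qF\|_2$ is at most a constant times the $L^2$ norm of the average of $F$ over a cube of side $\lfloor1/q\rfloor$. Lemmas \ref{cone} and \ref{vertical} therefore give
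\[
\|\Pi_qa_1\|_2\lesssim q^{3/2},\qquad\|\Pi_q(F_r-\E F_r)\|_2\lesssim r^{5/4}q^{1/2}\Gamma(r)^{1-\delta}.
\]
The lemma follows by iteration.
\end{proof}

\subsection{Comparison with the heat equation}

The next two lemmas turn smallness in $L^2$ at one scale into smallness in every $L^p$ at much larger scales.

\begin{lemma}\label{heat}
There is $c_0\in(0,1)$ with the following property. Let $L\le N$, let $s\le L^{c_0}$ be dyadic, and set $\varepsilon=(B(s)+1/s)^{1/3}$. Let $\Phi$ solve the heat equation with matrix $D_s$ on $[0,1]\times\R^3$, with $|\partial^i\Phi_t(u)|\lesssim(1+|u|)^{-2}$ for $i\le4$. Put $\varphi_t(x)=\Phi_{t/L^2}(x/L)$. Then, for $t\le L^2$,
\[
|U_{[0,t]}\varphi_0-\varphi_t|_2=O_*(\varepsilon L^{3/2}).
\]
The same holds in $\ell^2(\Lambda_N)$ for $\tilde U$ and $L=N$, if $\Phi_t\in\mathcal S$ has bounded derivatives up to order four.
\end{lemma}

\begin{proof}
Let $\psi_\tau=\varphi_{t-\tau}$. Let $g_0$ be random with $|g_0|_2=1$, and let $g_\tau=U^*_{[0,\tau]}g_0$. We have to bound $\langle g_t,\psi_t\rangle_t-\langle g_0,\psi_0\rangle_0$ uniformly in $g_0$. Up to end terms of size $O_*(\sqrt sL^{1/2})$, this difference is
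\begin{equation}\label{tel}
\frac1s\int_0^{(t-s)_+}\langle g_\tau,e_\tau\rangle_\tau\,d\tau,\qquad e_\tau=U_{[\tau,\tau+s]}\psi_{\tau+s}-\psi_\tau .
\end{equation}
Let $w(x)=(1+|x|/L)^{-2}$. Taylor's formula and the equation for $\Phi$ give
\[
m_\tau e_\tau=\partial\psi_\tau\cdot a+\partial^2\psi_\tau:a'+O_*(s^{3/2}L^{-3}w).
\]
Here $a$ and $a'$ are time shifts of the centred fields $a_s$ and $m_0(x)\big(\frac12E^\omega_{0,x}(X_s-x)^{\otimes2}-sD_s\big)$. The remainder contributes $O_*(\sqrt sL^{1/2})$ to \eqref{tel}.

Let $F$ be a component of $a$ or $a'$. With $\Delta$ the lattice Laplacian, write
\[
F=\bar F+\nabla^*\Psi,\qquad\bar F=L^{-2}(L^{-2}-\Delta)^{-1}F,\qquad\Psi=\nabla(L^{-2}-\Delta)^{-1}F .
\]
By Lemma \ref{cone}, $\bar F=O_*(s^CL^{-3/2})$ and $\Psi=O_*(s^C)$. We claim that
\begin{equation}\label{Psi}
|w\Psi|_2=O_*\big((\|\Psi\|_2+1)L^{3/2}\big).
\end{equation}
Indeed, $\Psi=K*F$ with $|K(x)|\lesssim(1+|x|)^{-2}e^{-|x|/CL}$. Cut $K$ at a radius $\ell$ which is a large power of $s$. The outer part of $\Psi$ is $O_*(s^C\ell^{-1/2})=O_*(1)$. For the inner part, the average of its square against $w^2L^{-3}$ differs from its mean by $O_*((s\ell)^CL^{-3/2})$. This is $O_*(1)$ if $c_0$ is small, which proves \eqref{Psi}.

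Now sum by parts in \eqref{tel} and use \eqref{energy}. The term with $a'$ is $O_*(s^CL^{1/2})$. The term with $a$ is
\[
O_*\big(L^{3/2}(\|\Psi\|_2+1)/s+s^CL\big).
\]
For $F=a$, Lemma \ref{low} and the boundedness of $B$ and $\Gamma$ give $\|\Pi_qa\|_2\lesssim sq(q\sqrt s)^{1/2}$. Sum this dyadically over $1/L\le q\le q_0=\min(\varepsilon^2,1)/\sqrt s$, and use $\|a\|_2\lesssim\sqrt sB(s)$ above $q_0$. We find
\[
\|\Psi\|_2/s\lesssim(q_0\sqrt s)^{1/2}+B(s)/(q_0\sqrt s)\lesssim\varepsilon .
\]
This proves the first assertion, if $c_0$ is small.

For the killed chain, take $w=1$ and use the smooth odd extension of $\Phi$. Now $g_\tau$ vanishes on the wall, so the summation by parts is unchanged. The error $e_\tau$ has the extra term $e'_\tau=-E^\omega_{\tau,x}[\psi_{\tau+s}(X_{\tau+s});\text{exit}]$. Let $d(x)$ be the distance to the wall. By \eqref{mom}, $e'_\tau(x)=O_*(s^CN^{-1}d(x)^{-2})$, so that $|de'_\tau|_2=O_*(s^C)$. By Hardy's inequality, $|g_\tau/d|_2\lesssim|\nabla g_\tau|_2$. Hence $e'$ contributes $O_*(s^CN)$ to \eqref{tel}.
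\end{proof}

\begin{lemma}\label{llt}
There is $c_1\in(0,1)$ with the following property. Let $t\le N^2$, let $s\le t^{c_1}$ be dyadic, and set $\varepsilon_1=(B(s)+1/s)^{c_1}$. Let $G_t$ be the centred Gaussian density with covariance $2tD_s$. Then $b_t=O_*(\varepsilon_1\sqrt t)$, and for every stationary field $F$ and every $p>2$,
\[
\big\|U_{[0,t]}F-G_t*(m_tF)/\bar m\big\|_2\le C_p\,\varepsilon_1\|F\|_p .
\]
\end{lemma}

\begin{proof}
Let $L=\sqrt t$ and $h_\tau(y)=P^\omega_{0,0}(X_\tau=y)/m_\tau(y)$. Let $\varrho=\varepsilon^{1/10}$, with $\varepsilon$ as in Lemma \ref{heat}. We may assume that $\varrho\le1/4$, and we have $\varrho\ge L^{-1/30}$. Let $K=G_{\varrho^2t}$ and $\tau\in[(1-\varrho)t,t]$.

Lemma \ref{heat} gives
\[
\big|U_{[\varrho^2t,\tau]}K(y-\cdot)-G_\tau(y-\cdot)\big|_2=O_*(\varepsilon\varrho^{-7}L^{-3/2}).
\]
Apply $U_{[0,\varrho^2t]}$ and evaluate at the origin. Using \eqref{nash} for the error and \eqref{mom} for the main term, we get
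\[
K*(m_\tau h_\tau)(y)=G_\tau(y)+O_*(\varrho L^{-3}).
\]
On the other hand,
\[
K*(m_\tau h_\tau)(y)-\bar mh_\tau(y)=\sum_zK(y-z)m_\tau(z)\big(h_\tau(z)-h_\tau(y)\big)+h_\tau(y)\big(K*m_\tau(y)-\bar m\big).
\]
The last term is $O_*(\varrho L^{-3})$, since $\mu$ is a product measure. The first has $\ell^2$ norm $\lesssim\varrho L|\nabla h_\tau|_2$. By \eqref{energy} and \eqref{nash}, the average of this norm over $\tau$ is $\lesssim\varrho^{1/2}L^{-3/2}$. Sum over $|y|\le RL$ and use \eqref{mom} outside this ball. The average over $\tau$ of $|h_\tau-G_\tau/\bar m|_1$ is then $O_*(R^3\varrho^{1/2}+1/R)$, and we choose $R=\varrho^{-1/8}$.

The operator $U^*_{[\tau,t]}$ is bounded on $\ell^1$ and maps $h_\tau$ to $h_t$. By \eqref{mom}, $|U^*_{[\tau,t]}G_\tau-G_t|_1=O_*(\varrho^{1/2})$. Hence $r(y)=|h_t(y)-G_t(y)/\bar m|$ satisfies $|r|_1=O_*(\varrho^{1/8})$. Finally,
\[
\Big(\sum_yr(y)|F(y)|\Big)^2\lesssim|r|_1\,\big(U_{[0,t]}|F|^2+G_t*|F|^2\big)(0).
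\]
For stationary $F$, the last factor has $L^{p/2}$ norm $\lesssim\|F\|_p^2$, and H\"older's inequality gives the second assertion. For the first, take $F(y)=y$, and use \eqref{mom} and $\sum_yyG_t(y)m_t(y)=O_*(L^{-1/2})$. One can take $c_1=\min(c_0/2,1/480)$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

\textbf{Step 1: improving the exponent.}
Let $t\le N^2$ be dyadic, $t\ge8$. Suppose that, for some $A\ge1$ and $0<\beta\le1/4$,
\begin{equation}\label{hyp}
B(r)\le Ar^{-\beta}\quad\text{for all dyadic }r<t .
\end{equation}
We claim that, with $c_2=c_1^2/32$ and a constant $C_A$ which does not depend on $\beta$,
\begin{equation}\label{step}
B(t)\le C_A\big(t^{-\beta(1+c_2)}+t^{-1/4}\log t\big).
\end{equation}
Fix $\delta=c_1^2/100$. For $r<t$, Lemma \ref{llt} gives $b^*_{[-r,0]}=O_*(r^{1/2-\beta c_1^2})$. By \eqref{interp} and H\"older's inequality,
\begin{equation}\label{Gam}
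\Gamma(r)^{1-\delta}\lesssim r^{-\beta'},\qquad\beta'=\beta(1+c_1^2/2).
\end{equation}
Let $\Sigma=\sum_{r<t}r^{1/4-\beta'}$. For dyadic $s<t$, Lemma \ref{low} gives
\begin{equation}\label{low2}
\|\Pi_qa_s\|_2\lesssim sq^{3/2}\Sigma+sq^2\,s^{1/2-\beta(1-\delta)} .
\end{equation}
This holds for all $q\ge1/N$, since for $q\ge s^{-1/2}$ it follows from \eqref{hyp}.

Set $\lambda=t^{-\beta}$. Let $n$ be the smallest power of two larger than $\lambda^{-c_1^2/4}$, and let $s=t/n\ge\sqrt t$. Then
\[
b_t=b_s+\sum_{j=1}^{n-1}U_{[0,js]}\,b_{[js,(j+1)s]} .
\]
Apply Lemma \ref{llt} to each term, with a small scale of order $t^{c_1/2}$. The $j$-th term has norm
\[
\lesssim\|G_{js}*a_s\|_2+\lambda^{c_1^2/2}s^{1/2-\beta(1-\delta)} .
\]
With $q=(js)^{-1/2}$, we have $\|G_{js}*a_s\|_2\lesssim\sum_{l\ge0}2^{-3l}\|\Pi_{2^lq}a_s\|_2$, which is bounded by the right-hand side of \eqref{low2}. Summing over $j$ and dividing by $\sqrt t$,
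\[
B(t)\lesssim t^{-1/4}\Sigma+n^{-1/4}\lambda^{1-\delta}\big(1+\log n+n\lambda^{c_1^2/2}\big).
\]
The second term is $\lesssim\lambda^{1+c_2}$. If $\beta'\le1/8$, the first is $\lesssim t^{-\beta'}$. Otherwise it is $\lesssim(t^{-\beta'}+t^{-1/4})\log t$, and $\beta'-\beta(1+c_2)$ is bounded away from zero. This proves \eqref{step}.

\medskip\noindent\textbf{Step 2: a first exponent.}
Choose $A\ge1$ with $B\le A/2$. If $\beta\le1/16$, then $t^{-1/4}\log t\lesssim t^{-2\beta}$. So there is $\lambda_0>0$, independent of $\beta$, such that the right-hand side of \eqref{step} is at most $t^{-\beta}$ whenever $t^{-\beta}\le\lambda_0$. By Lemma \ref{soft}, $B(t)\le\lambda_0$ for $t\ge t_0$, where we may take $t_0\ge8$. Choose $\beta\le1/16$ with $t_0^\beta\le2$. Then $B(t)\le At^{-\beta}$ holds if $t\le t_0$ or $t^{-\beta}\ge\lambda_0$. By induction it holds for all dyadic $t\le N^2$.

\medskip\noindent\textbf{Step 3: conclusion.}
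Finitely many applications of \eqref{step} give $B(t)\lesssim t^{-\beta}$ for every $\beta<1/4$, which is (a). Taking $\beta$ close to $1/4$ in \eqref{Gam}, we get $\Gamma(t)^{1-\delta}\lesssim t^{-1/4-c}$. Then (b) is Lemma \ref{vertical} with $L=N$.

Next, $\mathbf E[X_s\otimes(X_{2s}-X_s)]=-\E F_s/\bar m$. Hence $|D_{2s}-D_s|\lesssim B(s)^2\lesssim s^{-1/3}$, uniformly in $N$. For fixed $s$, $D_s$ converges as $N\to\infty$ by Lemma \ref{cone}. So $D^N:=D_s$ converges, where $s$ is the largest dyadic number not exceeding $N^{c_0}$.

Finally, apply Lemma \ref{heat} to $\tilde U^*$ on consecutive intervals of length $N^2$. The errors are summable, since the derivatives of $S^N_tf$ decay exponentially. Thus the left-hand side of (c) is bounded by a negative power of $N$, uniformly in $t$. It is also $\lesssim e^{-t/CN^2}$. The geometric mean of these two bounds gives (c). \qed

\section{Results on the dual walk}\label{s5}

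\subsection{Proof of \eqref{mom}}

The walk is a martingale with bounded jumps and rates, plus $\int_0^t(V/m(0))(\tau_{X_s}\eta_s)\,ds$, where
\begin{equation}\label{V}
V=\sum_{|e|=1}e\Big[m(0)m(e)+\sum_v\big(\gamma+\tfrac12e\cdot v\big)\eta(0,v)(1-\eta(e,v))\Big].
\end{equation}
The function $V$ is centred under $\mu$. It is a linear combination of terms $\bar\eta(x,v)g$, where $\bar\eta=\eta-\theta$, and $g=1$ or $g=\bar\eta(y,v')$ with $y\ne x$.

Let $Q$ be a cube of side of order $N$ around the origin, with $y$ removed. Let $V'$ be obtained by subtracting from each $\bar\eta(x,v)$ its average over $Q$. By stationarity, the integral of $(V-V')/m(0)$ has $L^p$ norm $\lesssim tN^{-3/2}\le\sqrt t$.

In three dimensions there is a flow in $Q$, from $\delta_x$ to the uniform measure, whose $\ell^2$ norm is bounded. This is the flow lemma of \cite{JM}, rerouted around $y$. Summing by parts and exchanging the two occupation variables on each bond, we get
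\[
\Big|\int V'f^2\,d\mu\Big|\lesssim\|f\|_{L^2(\mu)}\,\mathcal D(f)^{1/2},
\]
where $\mathcal D$ is the Dirichlet form of symmetric exclusion. The Dirichlet form of the environment seen from the walk is at least a constant times $\mathcal D$, because the label stays in place with probability at least $1/2$ at every fluid jump. By the Feynman--Kac formula, $\mathbf E\exp(\lambda\cdot\int_0^tV'/m(0)\,ds)\le e^{C|\lambda|^2t}$ for all $\lambda\in\R^3$.

Thus $\mathbf E|X_t|^p\lesssim t^{p/2}$ for $1\le t\le N^2$. The increments are stationary, so dyadic chaining with $p>2$ gives \eqref{mom}. \qed

\subsection{Proof of Lemma \ref{cone}}

All rates are bounded, so information travels at a bounded speed in the graphical construction of the fluid. For $R\ge Cs$, the variable $F(x)$ is therefore within $C_ps^Ce^{-R/C_p}$, in $L^p$, of a function of the initial occupations and the clocks within distance $R$ of $x$. Write $F$ as a telescopic sum over dyadic $R$. Split each term into $O(R^3)$ independent families and apply Rosenthal's inequality. The same argument applies to $|K*F|^2$ with $R\ge C(s+\ell)$. For $R<N/2$ the approximation can be chosen independently of $N$, which gives the last assertion. \qed

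\subsection{Proof of Lemma \ref{vertical}}

Let $Q,Q'$ be cubes of side $\lceil\sqrt s\rceil$ whose distance in the vertical direction $e_3$ of the torus is at least $R\sqrt s$. We show that, for each entry of $F_s$ and each $M$,
\begin{equation}\label{cov}
|Q|^{-2}\sum_{x\in Q,\,x'\in Q'}\big|\mathrm{Cov}(F_s(x),F_s(x'))\big|\le C_M\,s^2R^{-M}.
\end{equation}
The left-hand side is also at most $s^2\Gamma(s)^2$. Covering the support of $w$ by such cubes, we then bound the variance in the lemma by a constant times
\[
s^2\,\frac{\sqrt s}L\sum_{R\ge1}\min\big(\Gamma(s)^2,R^{-M}\big),
\]
which suffices if $M\delta>1$. In proving \eqref{cov} we may assume that $R$ is large.

\medskip\noindent\textbf{Step 1: truncation.}
Let $Q^+$ be $Q$ enlarged by $R\sqrt s/4$, and fix $x_Q\in Q$. For $x\in Q$, replace $b_s(x)$ by
\[
\hat b(x)=E^\omega_{0,x}[X_s-x_Q;\ X\text{ stays in }Q^+]-(x-x_Q).
\]
Do the same for $Q'$ and for the backward displacements. By \eqref{mom} the errors are $O_*(\sqrt sR^{-M})$, and the new variables are bounded by $CR\sqrt s$. From now on we consider one component.

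Let $\mathcal L$ be the generator of $(X,\eta)$, killed when $X$ leaves $Q^+$. It acts on $L^2$ of the measure $m(x)\mu(d\eta)$, $x\in Q^+$, whose norm we denote by $\|\cdot\|$. Let $u_\tau=e^{\tau\mathcal L}u_0$, where $u_0$ is the chosen component of $x-x_Q$. Then $\|u_0\|^2\lesssim(R\sqrt s)^5$ and $\E[\hat b(x)|\eta_0]=u_s(x,\eta_0)-u_0(x)$.

\medskip\noindent\textbf{Step 2: influence spreads diffusively in the vertical direction.}
We use Davies' exponential weights, in the spirit of the cutoff estimate of \cite{JLQY}. Let $d(z)$ be the vertical distance from $z$ to $Q^+$. Expand $u$ in the orthonormal basis of normalized products of the variables $\bar\eta(z,v)$ with $d(z)\ge1$. The coefficient $u(A)$ of a set $A$ is a function of $x$ and the remaining variables. Let $H(A)=\max_{(z,v)\in A}(d(z)-1)$, with $H(\emptyset)=0$. Let $W$ multiply $u(A)$ by $W_A=e^{H(A)/\sqrt s}$.

The part of $\mathcal L$ acting within $\{d\le1\}$ is dissipative and commutes with $W$. The generator of the moves inside any other horizontal layer preserves $\mu$ and annihilates constants. It therefore preserves the set of layers met by $A$, and it also commutes with $W$.

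The remaining moves are vertical jumps, which are \emph{symmetric} exchanges because the velocities are horizontal. Each of them permutes the sets $A$. A pair $\{A,A'\}$ with $H(A')\ge H(A)$ contributes to $\langle W^2u,\mathcal Lu\rangle$ the amount
\begin{multline*}
-\gamma\big\langle W_{A'}^2u(A')-W_A^2u(A),\,u(A')-u(A)\big\rangle\\
\le-\frac\gamma2W_A^2\|u(A')-u(A)\|^2+\frac Cs\,W_{A'}^2\|u(A')\|^2\,\mathbf 1\{H(A')>H(A)\}.
\end{multline*}
If $H(A')>H(A)$, then $A'$ has a single element at maximal distance, and that element is the one which moves. So each $A'$ occurs at most twice in the last term.

Let $\mathcal D_h$ be the part of the Dirichlet form due to fluid moves in $\{d\ge h\}$. Let $E_h$ be the conditional expectation given the variables in $\{d\le h\}$. Only sets with $H(A)\ge h-2$ contribute to $\mathcal D_h(u)$ or to $u-E_hu$. Since $Wu_0=u_0$, Gronwall's lemma gives
\begin{equation}\label{davies}
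\|u_s-E_hu_s\|^2+\int_0^s\mathcal D_h(u_\tau)\,d\tau\lesssim e^{-2h/\sqrt s}\|u_0\|^2 .
\end{equation}
The time integral of the full Dirichlet form is at most $\|u_0\|^2$. We take $h=R\sqrt s/8$.

\medskip\noindent\textbf{Step 3: factorization.}
Let $k_\tau(x,y)$ be the killed transition kernel given $\omega$. Up to a constant, the martingale $\E[\hat b(x)|\eta_\sigma,\sigma\le\tau]$ equals $\sum_yk_\tau(x,y)u_{s-\tau}(y,\eta_\tau)$. At a fluid move $o$, of rate $c_o$, it jumps by $\sum_yk_{\tau-}(x,y)\nabla_ou_{s-\tau}(y)$. Here $\nabla_ou(y)$ is the mean change of $u$ for a label at $y$. Since $\sum_xk_\tau(x,y)\lesssim1$,
\[
\sum_{x,x'}\E\big|\mathrm{Cov}(\hat b(x),\hat b(x')\,|\,\eta_0)\big|\lesssim\int_0^s\sum_o\int c_o\sum_y|\nabla_ou_\tau(y)|\sum_{y'}|\nabla_ou'_\tau(y')|\,d\mu\,d\tau,
\]
where $u'$ corresponds to $Q'$. Every move is at vertical distance at least $h$ from one of the two enlarged cubes. By Cauchy--Schwarz and \eqref{davies}, the right-hand side is $\lesssim(R\sqrt s)^8e^{-R/8}\lesssim|Q|^2sR^8e^{-R/8}$. The same holds for the backward displacements.

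Given $\eta_0$, the past and the future are independent. Hence, up to errors allowed in \eqref{cov}, we may replace $F_s(x)$ in the covariance by
\[
m_0(x)\,\E[\hat b^*(x)|\eta_0]\,\E[\hat b(x)|\eta_0],
\]
and likewise $F_s(x')$. By \eqref{davies} we may then apply $E_h$ to each of the two conditional expectations. The resulting variables for $x\in Q$ and $x'\in Q'$ depend on disjoint layers, so they are independent. This proves \eqref{cov}. \qed

\subsection{Proof of Lemma \ref{soft}}

We use Proposition \ref{FD}. Consider the coloured gas on $\T_N$ without the wall, with independent fair colours $\pm1$, and let $\sigma(x)=2\xi(x)-m(x)$. Fix a coordinate direction. Let $\mathcal I_t$ be the sum, over all labels, of the colour times the displacement in that direction. If $\mathcal G$ is generated by $\omega$ and $\sigma_0$, then $\E[\mathcal I_t|\mathcal G]=\sum_x\sigma_0(x)b_t(x)$. So it suffices to bound $N^{-3}\E(\E[\mathcal I_t|\mathcal G])^2=\E[m_0(0)b_t(0)^2]$.

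The compensator of $\mathcal I_t$ is $\int_0^t\sum_x\tau_xw$, where $w=\sigma(0)V/m(0)$ and $V$ is given by \eqref{V}. The function $w$ is admissible because $V$ is centred. Choose a local $u$ with $\|w+\mathsf Lu\|_{-}\le\varepsilon$. The space of functions $\sum_x\sigma(x)a_x(\eta)$ is invariant under $\mathsf L$ and $\mathsf L^*$, so by projection we may take $u$ in this space. Then
\[
M_t=\mathcal I_t+\Big[\sum_x\tau_xu\Big]_0^t-\int_0^t\sum_x\tau_x(w+\mathsf Lu)
\]
is a martingale. By Proposition \ref{FD}(b) with $k=0$, $N^{-3}\E(\mathcal I_t-M_t)^2\lesssim\varepsilon^2t+C_u$ for large $N$ and $t\le N^2$.

Let $M'$ be built from a second copy of the colours, independent of the first given $\mathcal G$. Then $\E(\E[M_t|\mathcal G])^2=\E[M_tM_t']$. The two martingales jump together only at fluid moves, so
\[
\E[M_tM'_t]=\int_0^t\sum_o\E\big[c_o\,\E[h_o(\tau)|\mathcal G]^2\big]\,d\tau .
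\]
Here $h_o$, the mean jump of $M$ at the move $o$, is local and linear in $\sigma$. By \eqref{nash} on the torus, $\E(\E[\sigma_\tau(x)|\mathcal G])^2\lesssim(1+\tau)^{-3/2}+N^{-3}$. Hence $N^{-3}\E[M_tM_t']\le C_u$, and $B(t)^2\lesssim\varepsilon^2+C_u/t$. \qed

\appendix

\section{The fluctuation--dissipation decomposition}\label{aA}

Results of this type are due to Landim and Yau \cite{LY} and to Esposito, Marra and Yau \cite{EMY}. We give a proof for the present model. It uses their truncation in the degree, and the comparison with a free operator from \cite{SVY}.

Let $\mathsf L$ be the generator of the coloured gas without the wall. It preserves the product measure whose marginal $\pi$ is Bernoulli($\theta$) in each velocity, with $\xi(x)$ Binomial$(m(x),1/2)$. For local functions on $\Z^3$, let
\[
\dd{f,g}=\sum_x\mathrm{Cov}(f,\tau_xg),\qquad\|f\|_+^2=-\dd{f,\mathsf Lf},\qquad\|w\|_-=\sup_{\|f\|_+\le1}\dd{w,f}.
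\]
Let $\mathcal C$ be the span of the centred one-site functions $m,\mom_1,\mom_2,\xi$. A centred local function $w$ is \emph{admissible} if $\dd{w,\phi}=0$ for all $\phi\in\mathcal C$. Every $\mathsf Lu$ is admissible. If $w$ is admissible, its projection $w^\nabla$ on $\bigoplus_x\tau_x\mathcal C$ is a sum of lattice gradients of elements of $\mathcal C$. We put $w^\circ=w-w^\nabla$.

\begin{proposition}\label{FD}
Let $w$ be admissible. Then $\|w\|_-<\infty$, and the following hold.
\begin{enumerate}
\item[(a)] $\inf_u\|w+\mathsf Lu\|_-=0$, where $u$ runs over local functions.
\item[(b)] For $k\in2\pi\Z^3$ and $T>0$ there is $C$, independent of $w$, such that on $\T_N$
\[
\limsup_{N\to\infty}\sup_{t\le TN^2}\frac1{tN^3}\,\E\Big|\int_0^t\sum_xe^{-ik\cdot x/N}\tau_xw^\circ\,ds\Big|^2\le C\|w\|_-^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathsf V$ be the space of centred functions in $L^2(\pi)$. Expand the formal sum $F=\sum_x\tau_xf$ in products of elements of $\mathsf V$ at distinct sites, which we call \emph{legs}. The component with $n$ legs is a symmetric, translation invariant kernel $f_n(x_1,\dots,x_n)\in\mathsf V^{\otimes n}$, which we extend by zero to the diagonals. All sums of kernels are taken modulo translations.

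\medskip\noindent\textbf{Step 1: contacts.}
Let $b$ run over the three bonds $(0,e_a)$, and assign the collisions at the origin to $(0,e_1)$. Let $\mathsf L_b$ and $\mathcal D_b$ be the generator and the Dirichlet form of the moves of $b$. Write $F=F_b^0+F_b^1+F_b^2$ according to the number of legs in $b$, and let $K(f)=\sum_b\|F_b^2\|_{L^2}^2$.

Let $s_n(f)$ be the Dirichlet form of $f_n$ for the dynamics which swaps the full states of neighbouring sites. This dynamics preserves the degree, and a swap can be realized by moves of the bond. Therefore $\sum_ns_n(f)\lesssim\sum_b\mathcal D_b(F)=\|f\|_+^2$. We claim that, uniformly in $n$,
\begin{equation}\label{hardy}
K(f_n)\lesssim n\,s_n(f).
\end{equation}
Let $\phi(z)$ be the $\ell^2$ norm of $f_n$ on $\{x_1-x_2=z\}$. If $z,z+e\ne0$, the swap of the bond $(x_1,x_1+e)$ maps this set bijectively onto $\{x_1-x_2=z+e\}$. So the energy of $\phi$ on $\Z^3\setminus\{0\}$ is bounded by the share of the first leg in the swap form. That graph is transient, so the energy controls $\phi(z)^2$. As there are $n$ legs and fewer than $n^2$ pairs, \eqref{hardy} follows.

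The form $\mathcal D_b$ is diagonal in the number $j$ of legs outside $b$. Accordingly, write $\|f\|_+^2=\sum_jd_j(f)$. Truncation to degree at most $n$ leaves the terms $j\le n-2$ unchanged and removes those with $j\ge n$. From the term $j=n-1$ it removes $F^2_b$. Hence, uniformly in $n$,
\begin{equation}\label{trunc}
\|f_{\le n}\|_+^2\lesssim\sum_jd_j(f)+K(f_{n+1}).
\end{equation}

\noindent\textbf{Step 2: comparison with a free operator.}
For $b=(x,y)$ with $y=x+e_a$, we have $\mathsf L_b^*1=\mom_a(y)-\mom_a(x)$, where $\mom_3=0$. Let $\mathsf a_z$ denote multiplication by $\mom_a(z)$ followed by integration over the site $z$, and set $\hat{\mathsf L}_b=\mathsf L_b-\mathsf a_y+\mathsf a_x$. The added terms telescope, and both $\hat{\mathsf L}_b$ and its adjoint annihilate functions with no leg in $b$. So
\[
\dd{g,\mathsf Lf}=\sum_b\sum_{i,j\in\{1,2\}}\big\langle G_b^i,\hat{\mathsf L}_bF_b^j\big\rangle .
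\]
The two-leg part of $\hat{\mathsf L}_bF^1_b$ is that of $\mathsf L_bF_b^1$. The two-leg part of $\hat{\mathsf L}_b^*G_b^1$ is that of $\mathsf L_b'G_b^1$, where $\mathsf L_b'=\mathsf L_b^*-\mathsf L_b^*1$ generates the reversed moves. Therefore
\begin{equation}\label{split}
|\langle G_b^2,\hat{\mathsf L}_bF_b^1\rangle|\lesssim\|G_b^2\|_{L^2}\,\mathcal D_b(F_b^1)^{1/2},\qquad|\langle G_b^1,\hat{\mathsf L}_bF_b^2\rangle|\lesssim\mathcal D_b(G_b^1)^{1/2}\,\|F_b^2\|_{L^2} .
\end{equation}
Let $\Lambda(k):\mathsf V\to\mathsf V$ be the Fourier symbol of the compression of $\mathsf L$ to degree one. Let $\Lambda$ act on kernels leg by leg, that is, as the multiplier $\sum_i\Lambda(k_i)$. The terms with $i=j=1$ agree with $\langle g,\Lambda f\rangle$, except when two legs lie in one bond. It follows that
\begin{equation}\label{free}
|\dd{g,\mathsf Lf}-\langle g,\Lambda f\rangle|\lesssim K(g)^{1/2}\|f\|_++\|g\|_+K(f)^{1/2}+K(g)^{1/2}K(f)^{1/2}.
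\end{equation}
The only conserved elements of $\mathsf V$ are those of $\mathcal C$. Indeed, invariance under (C2) and (F1) forces a function to be affine in $\xi$ and the $\eta(\cdot,v)$, and (F2) leaves only mass and momentum. Hence $-\mathrm{Re}\,\Lambda(k)$ is comparable to $|k|^2+P$, where $P$ is the projection on $\mathcal C^\perp$.

The \emph{free form} $-\langle f,\Lambda f\rangle$ also controls $K(f)$ in bounded degree, by transience. By \eqref{hardy} and \eqref{free}, it is therefore equivalent to $\|f\|_+^2$ in bounded degree. With \eqref{trunc}, this shows that $\|w\|_-<\infty$. It also shows that each element $g$ of the completion $\mathcal H_+$ of the local functions has kernels $g_n$, with $g_{\le n}\in\mathcal H_+$ and $\sum_ns_n(g)<\infty$. By \eqref{hardy},
\begin{equation}\label{liminf}
\liminf_{n\to\infty}K(g_n)=0 .
\end{equation}

\noindent\textbf{Step 3: proof of (a).}
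By the Hahn--Banach theorem, it suffices to show that $\dd{g,w}=0$ if $g\in\mathcal H_+$ and $\dd{g,\mathsf Lu}=0$ for all local $u$. For $u$ of degree at most $n$, \eqref{split} gives
\begin{equation}\label{flux}
|\dd{g_{\le n},\mathsf Lu}|=|\dd{g_{n+1},\mathsf Lu}|\le CK(g_{n+1})^{1/2}\|u\|_+,
\end{equation}
with $C$ independent of $n$. We now justify the choice $u=g_{\le n}$.

By \eqref{free} and \eqref{flux}, the functional $u\mapsto\langle g_{\le n},\Lambda u\rangle$ is bounded for the free form on kernels which vanish on the diagonals. It is then bounded on all kernels. Indeed, the free form controls the $\ell^2$ norm of $u$ on the diagonals, and $K(g_{\le n})<\infty$. So the Fourier transform of $\Lambda^*g_{\le n}$ lies in the weighted $L^2$ space dual to the free form. The continuous extension of the functional to $u=g_{\le n}$ is thus an absolutely convergent Fourier integral, and it equals minus the free form of $g_{\le n}$.

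The difference in \eqref{free} is a bounded bilinear form in bounded degree. We conclude that $\dd{g_{\le n},\mathsf Lu}\to-\|g_{\le n}\|_+^2$ as $u\to g_{\le n}$. By \eqref{flux}, $\|g_{\le n}\|_+^2\lesssim K(g_{n+1})$. Since $\dd{g,w}=\dd{g_{\le n},w}$ for large $n$, \eqref{liminf} gives $\dd{g,w}=0$.

\medskip\noindent\textbf{Step 4: proof of (b).}
For a stationary Markov process with Dirichlet form $\mathcal D$, one has (see \cite{KLO})
\[
\E\Big|\int_0^tV\,ds\Big|^2\le Ct\,\sup\big\{|\langle V,F\rangle|^2:\ \mathcal D(F)+t^{-1}\|F\|_{L^2}^2\le1\big\}.
\]
So let $F^N$ satisfy $\mathcal D(F^N)+N^{-2}\|F^N\|_{L^2}^2\le N^3$. We must show that its pairing with $N^{-3}\sum_xe^{-ik\cdot x/N}\tau_xw^\circ$ is asymptotically at most $C\|w\|_-$. We may assume that $F^N$ transforms under translations as that sum does. We may also remove its component in $\bigoplus_x\tau_x\mathcal C$. This component is orthogonal to $w^\circ$, and its Dirichlet form is $\lesssim|k|^2N^3$.

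Steps 1 and 2 apply to $F^N$, with all quantities taken per site. The only change is an error $C_n/N$ in \eqref{hardy}, because on the torus $\phi(z)^2\lesssim|\nabla\phi|_2^2+N^{-3}|\phi|_2^2$. Moreover, Sobolev's inequality bounds $|\phi|_6$. Along a subsequence, the kernels of $F^N$ therefore converge pointwise to translation invariant kernels $g_n$. These have finite free form and lie in $\ell^6$, so they are limits of finitely supported kernels, and $g_{\le n}\in\mathcal H_+$.

By Fatou's lemma, $\sum_jd_j(g)+\sum_ns_n(g)\le C$. Then \eqref{hardy} and \eqref{trunc} give $\liminf_n\|g_{\le n}\|_+\le C$. The pairing converges to $\dd{w,g_{\le n}}$ for every large $n$, which proves (b).
\end{proof}

\section{Proof of Proposition \ref{fluid}}\label{aB}

Part (b) is the analogue, for the transverse modes of the present fluid, of the theorem of \cite{BEM}. Conditional expectation given $\eta$ commutes with $\mathsf L$, so Proposition \ref{FD} holds within functions of $\eta$. For a centred local $f$, $\|N^{-3/2}\sum_xg(x/N)\tau_xf\|_2\lesssim\|g\|_\infty$. Hence it suffices to treat $g$ which are step functions in time and trigonometric polynomials in space.

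Fix $k\in2\pi\Z^3$ and write $\hat f_t=N^{-3/2}\sum_xe^{-ik\cdot x/N}(\tau_xf(\eta_{tN^2})-\E f)$. If $w$ is admissible, then $N\hat w^\nabla$ is, up to $O(1/N)$ in $L^2$, a fixed linear combination of $\hat m,\hat\mom_1,\hat\mom_2$. By Proposition \ref{FD}(b),
\begin{equation}\label{small}
\int_0^t\hat w_s\,ds=O(1/N)\quad\text{in }L^2 .
\end{equation}
Recall \eqref{J}, and let $T_a=\frac12(A_a^++A_a^-)$. After centring, $J_a-\kappa\mom_a$ and $T_a-\kappa m/2$ are admissible. This proves (a).

Let $q_a=-iN(1-e^{-ik_a/N})$, which tends to $k_a$. The conservation laws read
\[
N^2\mathsf L\hat m=-\gamma|q|^2\hat m-iN(q_1\hat J_1+q_2\hat J_2),\qquad N^2\mathsf L\hat\mom_a=-\gamma|q|^2\hat\mom_a-iNq_a\hat T_a,
\]
and the associated martingales have bounded variance. Suppose that $k'=(k_1,k_2)\ne0$. Integrate in time, divide by $N$, and use \eqref{small} and $\kappa\ne0$. We find that the time integrals of $\hat m$ and $k_1\hat\mom_1+k_2\hat\mom_2$ tend to zero. So, under time integrals, $\hat\mom_1$ and $\hat\mom_2$ may be replaced by $k_2Z/|k'|$ and $-k_1Z/|k'|$, where
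\[
Z=\frac{q_2\hat\mom_1-q_1\hat\mom_2}{|k'|},\qquad N^2\mathsf LZ=-\gamma|q|^2Z-iN\zeta_N\hat w,\qquad\zeta_N=\frac{q_1q_2}{|k'|},
\]
and $w=T_1-T_2$ is admissible.

Choose $u_\varepsilon$ with $\|w+\mathsf Lu_\varepsilon\|_-\le\varepsilon$. Since $\|u\|_+\le\|\mathsf Lu\|_-$, the limit $\nu_*=\lim_{\varepsilon\to0}\|u_\varepsilon\|_+^2/\chi$ exists. Let $M$ be the Dynkin martingale of $Z-i\zeta_N\hat u_\varepsilon/N$. Apply Proposition \ref{FD}(b) to $(w+\mathsf Lu_\varepsilon)^\circ$, and the replacement above to $(w+\mathsf Lu_\varepsilon)^\nabla$. For some $a_\varepsilon\in\mathbb C$, we get
\begin{equation}\label{OU}
\limsup_{N\to\infty}\sup_{t\le T}\Big\|Z_t-Z_0+a_\varepsilon\int_0^tZ_s\,ds-M_t\Big\|_2\lesssim\varepsilon .
\end{equation}
The jumps of $M$ vanish as $N\to\infty$. Its brackets are time integrals of spatial averages of local functions, so they concentrate around their means. The symmetric part of $N^2\mathsf L$ maps $Z$ to $-\gamma|q|^2Z$, so the cross term between $Z$ and $\hat u_\varepsilon/N$ vanishes in the limit. Thus
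\[
\E|M_t|^2\to2t\big(\chi\gamma|k|^2+k_1^2\,\Xi(k)\|u_\varepsilon\|_+^2\big),
\]
which tends to $2t\chi\nu(k)$ as $\varepsilon\to0$. Brackets between modes whose wave vectors do not add up to zero vanish in the limit. By the martingale central limit theorem, for wave vectors taken modulo sign, the martingales converge to independent complex Brownian motions. These are independent of the limits of the initial values, which are independent Gaussian variables of variance $\chi$.

It remains to identify $a_\varepsilon$. The same decomposition with $u=0$ gives $\limsup_N\|Z_t-Z_0\|_2\lesssim\sqrt t$ for $t\le1$. So $\|\int_0^tZ_s\,ds\|_2$ is bounded below for a small fixed $t$, and \eqref{OU} shows that $a_\varepsilon$ stays bounded. Let $a$ be a limit point. By \eqref{OU} and Gronwall's lemma, the finite-dimensional distributions of $Z$ converge to those of an Ornstein--Uhlenbeck process with drift $-aZ$. Stationarity forces $\mathrm{Re}\,a=\nu(k)$. By the symmetry $(x,v)\mapsto(-x,-v)$, the limit of $\E[Z_t\bar Z_0]$ is real, so $a=\nu(k)$. Time integrals converge as well, by the bound on $\|Z_t-Z_0\|_2$.

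If $k'=0$, the same argument applies to $Z=\hat\mom_1$ with $\zeta_N=0$. For $k=0$ this mode is real and constant in time. The limit of the time integrals of $\hat\mom_1$ therefore has the covariance of $\mathcal W$, which proves (b). \qed

\end{document}
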